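\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{defi}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sX}{\mathsf X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\bf\Large The Boltzmann--Grad Limit of Hard Spheres with a Long--Range Force: Derivation of the Vlasov--Boltzmann Equation}
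\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract.} We consider about $\e^{-2}$ identical hard spheres of diameter $\e$ on the three--dimensional torus, which also interact through a smooth pair potential of macroscopic range and strength $\e^2$. The dynamics is Hamiltonian, and only the initial data are random. We prove that, on a short time interval independent of $\e$, chaos propagates and the empirical measure converges to the solution of the nonlinear Vlasov--Boltzmann equation.

In this system every particle acts on every other, and collisions amplify the effect, so the trajectories are not determined by small groups of particles. We compare the system with an auxiliary one, whose field is built from finitely many noisy samples of the density. The comparison keeps the initial and final positions fixed and rests on the convexity of the spheres. The singular collisions that would prevent it are excluded by showing that the samples cannot detect any small group of particles.

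\medskip\noindent
{\bf Keywords.} Kinetic theory, low--density limit, mean--field limit, Vlasov--Boltzmann equation, propagation of chaos

\section{Introduction}

\subsection{Lanford's theorem and long--range forces}

Lanford derived the Boltzmann equation from the dynamics of hard spheres for short times \cite{La75}; see also \cite{Sp91,CIP94,GST13}. His theorem has since been refined in several directions. Pulvirenti and Simonella measured the defect of factorization through the correlation errors \cite{PS17}. Bodineau, Gallagher, Saint--Raymond and Simonella obtained fluctuations and large deviations \cite{BGSS23}. Deng, Hani and Ma removed the restriction to short times \cite{DHM24,DHM25}, and their result has been extended to potentials \cite{DJW26,OA26}.

In all these works the range of the force is microscopic. The opposite case, a weak smooth force of macroscopic range, leads to the Vlasov equation \cite{BH77,Do79}. A standard model of a molecule, which goes back to van der Waals, has both features: a hard core and a weak tail. The expected kinetic equation is then the {\em Vlasov--Boltzmann equation}
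\begin{equation}\label{VB}
\pa_tf+v\cdot\nabla_xf+F[f]\cdot\nabla_vf=Q(f,f),\qquad F[f]=-\nabla\Phi*\int f\,dv,
\end{equation}
where $\Phi$ is the tail and $Q$ is the hard sphere collision operator. Equations of this type are used for condensing vapours and for plasmas \cite{Gr71,Gu02}. To our knowledge, \eqref{VB} has not been derived from Newton's equations, even for short times. Results on the linear Boltzmann equation with long--range forces can be found in \cite{DP99,Ay17}.

The purpose of this paper is to derive \eqref{VB}, for an arbitrary smooth $\Phi$ and on a time interval of Lanford's type.

\subsection{Why the two limits do not combine}

The mean--field limit relies on the stability of trajectories, which collisions destroy: each collision multiplies a small displacement by a factor of order $\e^{-1}$.

The Boltzmann--Grad limit relies on the fact that a trajectory is determined by a few other particles, and the tail destroys this. Deleting one particle changes the field by $O(\e^2)$. For a particle that undergoes a few collisions, the resulting change of trajectory is of order one. Such particles form a positive fraction of the gas, however short the time interval.

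In terms of the BBGKY hierarchy, the mean--field term contains a velocity derivative, and the correlation functions have no derivatives bounded uniformly in $\e$. Thus even Lanford's a priori bound is not available.

\subsection{Strategy: sampling, masking and shadowing}

In a {\em prescribed} field the gas splits into small collisional clusters, and its law is a polymer gas, as in \cite{BGSS22}. The self--consistent field, however, records every collision exactly. Conditioning on it leaves no randomness.

We therefore introduce a {\em sampled system}. Its field is reconstructed from noisy observations of the density, taken at time intervals of length $h$. The law of this system is an explicit mixture of laws with prescribed fields. The proof has three steps.

\smallskip\noindent
{\em Masking.} The effect of any small cluster on the observations can be reproduced by rearranging other, very simple clusters. Hence the observations cannot favour a rare cluster, and the sampled system satisfies Lanford's a priori bound. This step needs the number $h\e^{-2}$ of collisions per interval to exceed the number $h^{-1}$ of observations.

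\smallskip\noindent
{\em Shadowing.} Take a true trajectory that stays away from grazing and triple collisions. It is close to a sampled trajectory with the same collisions and the same initial and final positions. This correspondence distorts probabilities by a bounded factor. It needs the sampling error, of size $h^{7/2}$, to be smaller than $\e^3$, the margin of the closest near miss in the whole gas.

\smallskip\noindent
{\em Exclusion of singularities.} The first two steps give Lanford's bound for the true system until it first approaches a singularity. The bound in turn shows that this approach is improbable.

\smallskip
The two conditions on $h$ are compatible: they read $\e\ll h\ll\e^{6/7}$.

Several ideas are borrowed. The positivity of the second variation of the action is the defocusing mechanism of Sinai \cite{Si70}; see also \cite{BFK98}. Replacing an initial value problem by a boundary value problem is the usual method of shadowing in hyperbolic dynamics. The use of Laplace noise, and the form of the masking inequality, come from differential privacy \cite{DMNS06}. In our case the added noise is far too small to hide a particle, and the hiding is done by the gas.

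\subsection{Plan of the paper}

Section \ref{sec:main} contains the model and the theorem. Section \ref{sec:ext} treats the gas in a prescribed field. The three steps are carried out in Section \ref{sec:proof}. The appendices contain a local limit estimate, a computation of determinants and the local theory of \eqref{VB}.

\section{Assumptions and main result}\label{sec:main}

\subsection{The particle system}

Let $\T^3=\R^3/\mathbb Z^3$, let $\Phi\in C^\infty(\T^3)$ be even, and put $\mu=\e^{-2}$. A configuration $Z$ is a finite family of states $z_i=(x_i,v_i)\in\T^3\times\R^3$ whose {\em gaps} $|x_i-x_j|-\e$ are nonnegative. Between collisions,
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=F(t,x_i),\qquad F=-\nabla\Phi*\rho,\qquad \rho(t)=\frac1\mu\sum_j\delta_{x_j(t)} .
\end{equation}
At a collision of $i$ and $j$ we write $\om=(x_i-x_j)/\e$. We denote by $w=v_i-v_j$ the incoming relative velocity and by $u=-w\cdot\om>0$ the normal speed. The outgoing velocities are $v_i+u\om$ and $v_j-u\om$.

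The flow preserves Lebesgue measure. For almost all data it has finitely many collisions in bounded time, none of them grazing or multiple \cite{Al75,MPPP76}. The same holds when $F$ is replaced by a prescribed smooth field.

\subsection{The initial state}

The initial law $\P$ is the grand canonical state with densities
\begin{equation}\label{gibbs}
\frac1{\mathcal Z_\e}\,\frac{\mu^n}{n!}\prod_{i=1}^nf_0(z_i)\prod_{i<j}\one_{\{|x_i-x_j|>\e\}},\qquad n\ge0 .
\end{equation}

\begin{hyp}\label{hyp}
The function $f_0$ is a strictly positive $C^1$ probability density, and for some $C,\beta>0$,
$$f_0\le Ce^{-\beta|v|^2},\qquad |\nabla_{x,v}\log f_0|\le C(1+|v|^2).$$
\end{hyp}

\subsection{Result}

The collision operator in \eqref{VB} is
$$Q(f,f)(v)=\int_{\R^3\times S^2}\big((v-v_*)\cdot\om\big)_+\big(f(v')f(v'_*)-f(v)f(v_*)\big)\,dv_*\,d\om ,$$
with $v'=v-((v-v_*)\cdot\om)\om$ and $v_*'=v_*+((v-v_*)\cdot\om)\om$. For short times, \eqref{VB} has a unique mild solution $f$ with datum $f_0$ and Gaussian decay (Appendix C). We set
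$$\pi_t(\varphi)=\frac1\mu\sum_i\varphi(z_i(t)).$$

\begin{thm}\label{thm}
Under Hypothesis \ref{hyp} there is $T>0$, depending only on $f_0$ and $\Phi$, with the following property. For every $t\le T$ and every bounded Lipschitz function $\varphi$,
\begin{equation}\label{lln}
\pi_t(\varphi)\longrightarrow\int\varphi f(t)\,dx\,dv\qquad\text{as }\e\to0,
\end{equation}
in $L^p(\P)$ for all $p<\infty$. Moreover, with probability tending to one, the graph of the collisions in $[0,T]$ has no connected component with more than $|\log\e|^2$ particles.
\end{thm}

\subsubsection*{Comments on the result}

\noindent(1) By \eqref{lln}, each rescaled correlation function $f^\e_j(t)$ converges weakly to $f(t)^{\otimes j}$. Equivalently, the Boltzmann error terms of \cite{PS17} tend weakly to zero at each fixed order.

\smallskip\noindent(2) No sign or smallness condition is imposed on $\Phi$. The noise used below belongs to the proof and is absent from the model.

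\smallskip\noindent(3) The time $T$ is short. We do not reach the whole lifespan of $f$, as \cite{DHM25} does for $\Phi=0$, and we do not treat singular potentials such as the Coulomb one.

\medskip\noindent
{\bf Conventions.} Constants $c,C$ depend only on $f_0$ and $\Phi$. We take $T\le1$ small, and then $\e$ small. We put $L=|\log\e|$ and write $A\lesssim B$ for $A\le CL^CB$. All estimates are uniform in a time horizon $\tau\in[0,T]$.

\section{The gas in a prescribed field}\label{sec:ext}

A gradient field $E$ on $[0,\tau]\times\T^3$ is {\em admissible} if
\begin{equation}\label{adm}
\|\nabla_x^jE\|_\infty+\|\nabla_x^j\pa_tE\|_\infty\le\Lambda_j\qquad(j\ge0).
\end{equation}
The constants $\Lambda_j$ depend only on $f_0$ and $\Phi$, and are fixed in Section \ref{sec:sampled}. We denote by $\P^E$ the law of the hard sphere gas that starts from \eqref{gibbs} and moves in the admissible field $E$.

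\subsection{Clusters}

A {\em cluster} is a finite system whose collision graph on $[0,\tau]$ is connected. Two clusters are {\em compatible} if the particles of one stay at distance greater than $\e$ from those of the other. Let $\nu$ be the restriction of $\sum_n\frac{\mu^n}{n!}f_0^{\otimes n}$ to the initial data of clusters.

Under $\P^E$, the clusters of $Z$ form a Poisson process of intensity $\nu$, conditioned on pairwise compatibility. In particular we have the Mecke formula
\begin{equation}\label{mecke}
\E^E\sum_{\g\subset Z}\psi(\g,Z\setminus\g)=\int\nu(d\g)\,\E^E\big[\psi(\g,Z)\,\one_{\{\g\text{ compatible with }Z\}}\big].
\end{equation}
There is a similar formula for sums over $j$ distinct {\em marked} particles, with $\g$ the union of their clusters. In it, $\nu$ is replaced by $\nu_j$, the restriction of $\sum_n\frac{\mu^{j+n}}{n!}f_0^{\otimes(j+n)}$ to the systems in which every cluster contains one of the first $j$ particles.

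The {\em weight} of a finite system is $\|\g\|=\sum_{i\in\g}(1+|v_i(0)|^2)$. At later times this sum is at most $C\|\g\|$.

\subsection{The tree estimate}

\begin{lem}\label{lem:tree}
There is $\kappa>0$ such that, for $j\le3$ and $t\le\tau$, the image of $e^{\kappa\|\g\|}\nu_j(d\g)$ under the states of the marked particles at time $t$ has density at most $C\mu^j\exp(-\kappa\sum_{i\le j}|v_i|^2)$.
\end{lem}

\begin{proof}
A cluster cannot be translated rigidly in a nonconstant field, so we assemble it from backward clusters.

The {\em backward cluster} of the marked particles at time $t$ consists of these particles and of those from which a time--ordered chain of collisions leads to them. Follow each unmarked particle only until its last collision in such a chain. Read backwards, this is one of Lanford's interacting backwards flows \cite[Section 3.4]{PS17}. Its state at time zero is parametrized by the marked states and by the time, parent, impact vector and velocity of each creation. Each creation contributes a factor $\e^2u$ to the Jacobian, and $\e^2$ cancels $\mu$.

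Suppose that the flow has $n$ particles. Let $\mathcal H$ be the sum of the squares of the marked velocities and of the velocities at creation. The sum $\sum|v_i|^2$ along the flow is always at most $2\mathcal H+Cn$, and at time zero it is at least $\mathcal H/2-Cn$. This is all that Lanford's short time estimate needs \cite[Lemma 4.2]{PS17}. For $\kappa$ and $T$ small, it bounds the integral of $e^{2\kappa\|\cdot\|}$ over backward clusters, at given marked states, by $C\mu^j\exp(-\kappa\sum_{i\le j}|v_i|^2)$.

Let $A_0$ be this backward cluster. If $A_m$ is not the whole system, let $s_m$ be the first time at which a particle $i\in A_m$ collides with a particle outside $A_m$. Until then $A_m$ moves as if it were isolated. The backward cluster of the partner just before $s_m$ is disjoint from $A_m$, and we add it to form $A_{m+1}$. By the previous bound with $j=1$, the integral of $e^{2\kappa\|A_{m+1}\setminus A_m\|}$ over the added particles, for given $i$ and $s_m$, is at most $C_1(1+|v_i(s_m)|)\,ds_m$.

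For $i\in A_m$ let $e_i$ be the largest $s_l$ with $l<m$ and $i\in A_l$, or $0$ if there is none. The particle that collides at $s_m$ has $e_i<s_m$. Using the isolated motion of $A_m$, define
$$\Theta_m(s)=2C_1\sum_{i\in A_m}\int_0^s(1+|v_i(s')|)\one_{\{s'>e_i\}}\,ds'.$$
If we insert the factor $e^{-\Theta_m(s_m)}$, stage $m$ contributes at most $\frac12\int\Theta_m'e^{-\Theta_m}\le\frac12$.

For each particle, the time intervals used at different stages are disjoint. Hence $\sum_m\Theta_m(s_m)\le CT\|\g\|\le\kappa\|\g\|$, and the inserted factors are paid for by half of the exponent $2\kappa\|\g\|$. Summing over the number of stages gives the lemma.
\end{proof}

We shall use the following observation twice. If a particle $(x,v)$ comes within $\e$ of a Lipschitz curve $\bar x$ during $[0,\tau]$, then
\begin{equation}\label{touch}
\one_{\{|x(0)-\bar x(0)|\le2\e\}}+\frac1\e\int_0^\tau(|v|+|\dot{\bar x}|)\,\one_{\{|x-\bar x|\le2\e\}}\,dt\ \ge\ 1 .
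\end{equation}

\subsection{Concentration}

Let $f^E$ be the solution of \eqref{VB} with $F[f]$ replaced by $E$ (Appendix C).

\begin{prop}\label{prop:conc}
(i) If $\psi$ is real and $|\psi(\g)|\le\|\g\|$, then $X=\sum_{\g\subset Z}\psi(\g)$ satisfies
$$\P^E(|X-\E^EX|\ge\eta\mu)\le2e^{-c\eta^2\mu}\qquad(0<\eta\le1).$$
(ii) For $t\le\tau$ and $\varphi$ bounded and continuous, $\E^E\pi_t(\varphi)-\int\varphi f^E(t)\to0$, uniformly over admissible $E$.
\end{prop}

\begin{proof}
(i) By \eqref{touch} and Lemma \ref{lem:tree},
$$\int\nu(d\g')\,e^{\kappa\|\g'\|}\one_{\{\g'\text{ incompatible with }\g\}}\le C(T+\e)\|\g\|\le\frac\kappa2\|\g\| .$$
We apply the Koteck\'y--Preiss criterion \cite{KP86} in the form of \cite[Theorem 1]{Ue04}. It states the following for a complex activity $\nu'$ and a function $\mathsf a\ge0$. If the integral of $e^{\mathsf a}|\nu'|$ over the polymers incompatible with $\g$ is at most $\mathsf a(\g)$ for all $\g$, then the cluster expansion of the logarithm of the partition function converges absolutely, with sum bounded by $\int e^{\mathsf a}d|\nu'|$.

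Take $\mathsf a=\kappa\|\cdot\|/2$ and $\nu'=e^{\theta\psi}\nu$. Then $\log\E^Ee^{\theta X}$ is analytic and $O(\mu)$ for $|\theta|<\kappa/2$. The inequalities of Cauchy and Chebyshev give (i).

(ii) This is Lanford's argument. By compactness we may assume that the fields converge, with their space derivatives. The tree expansion of the one--particle function is bounded as in the first part of the proof of Lemma \ref{lem:tree}. It converges term by term, provided that in almost every limiting backwards flow the particles meet only at creations.

For small $T$, the position reached from a given point after a nonzero time is a bi--Lipschitz function of the starting velocity, on the covering space. So the velocities that lead to a meeting with a given Lipschitz curve form a null set. For lines born at different times this suffices, since the velocity of the line created last has a density given the earlier parameters. For the two lines leaving one creation, we integrate over the root state. By induction the state $(x,v)$ of every line has a density. Hence so does $(x,v',v'_*)$, and the same argument applies.
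\end{proof}

\subsection{Regularity in time}

Put $\rho_\g(t)=\sum_{i\in\g}\delta_{x_i(t)}$, with Fourier coefficients $\hat\rho_\g(t,k)$. The first bound below is a virial estimate, of the kind found in \cite{De16}.

\begin{lem}\label{lem:reg}
Let $\g$ be a system with $\|\g\|\le6L^2$ that moves in an admissible field. Then its collisions satisfy $\sum_cu_c\lesssim1$. Moreover, $\pa_t^2\hat\rho_\g(\cdot,k)$ is the sum of a function with supremum and variation $\lesssim|k|^3$ and a measure of total variation $\lesssim\e|k|^3$.
\end{lem}

\begin{proof}
Let $\chi$ be even, smooth on $\T^3\setminus\{0\}$ and equal to $|x|$ near $0$. Then $D^2\chi\ge-C$. The quantity $\sum_{i<j}\nabla\chi(x_i-x_j)\cdot(v_i-v_j)$ is $\lesssim1$, and between collisions its derivative is at least $-CL^C$. At a collision the term of the colliding pair increases by $2u$, while each third particle contributes at least $-C\e u$. This gives the first claim.

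By conservation of momentum, $\pa_t\hat\rho_\g$ jumps at a collision by $O(\e|k|^2u)$. The pointwise second derivative jumps by $\lesssim|k|^2u$. Between collisions the third derivative is $\lesssim|k|^3$.
\end{proof}

\section{Proof}\label{sec:proof}

We fix the parameters
\begin{equation}\label{par}
h=\e^{0.95},\qquad \sigma=\e^{3.3},\qquad \zeta=\e^{0.02},\qquad b=10^{-2},\qquad a=10^{-4},\qquad r=\e^{2a}.
\end{equation}

\subsection{The sampled system}\label{sec:sampled}

For a system $\g$, let $o(\g)\in\R^H$ list the real and imaginary parts of
$$\hat\rho_\g(0,k),\qquad \int_0^{jh}\hat\rho_\g(t,k)\,dt\qquad(0<jh\le\tau,\quad 0<|k|\le\e^{-a}),$$
with one $k$ from each pair $\pm k$. Thus $H\le C\e^{-0.95-3a}$, and $o$ is additive over clusters.

A vector $O\in\R^H$, regarded as an approximation of $o(Z)/\mu$, defines a field as follows. Call its entries $O_0(k)$ and $I_j(k)$, $j>0$. For $j\le0$ put
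$$I_j(k)=jh\,O_0(k)+\tfrac12(jh)^2\,\hat\rho_1(k),\qquad \rho_1=-\dv\int vf_0\,dv .$$
Fix a $C^2$ cubic spline $\vartheta$, with integer knots and compact support in $[0,\infty)$, such that $\sum_jp(j)\vartheta(t-j)=p(t)$ for all cubic polynomials $p$. Such a spline exists. Indeed, the $B$--spline acts on cubics as an invertible operator that commutes with translations, and its inverse is a polynomial in the backward difference. Set
\begin{equation}\label{EO}
E[O](t)=-\nabla\Phi*\sum_{0<|k|\le\e^{-a}}e^{2\pi ik\cdot x}\,\frac d{dt}\sum_jI_j(k)\,\vartheta(t/h-j).
\end{equation}
This field is quadratic in $t$ on each {\em window} $[jh,(j+1)h]$. At time $t$ it involves only $O_0$ and the $I_j$ with $jh<t$.

Let $\xi\in\R^H$ be independent of the initial data, with density
$$g(\xi)=(2\e^{3.4})^{-H}\exp(-\e^{-3.4}|\xi|_1).$$
The {\em sampled system} is the hard sphere gas in the field $E[O]$, where $O=o(Z)/\mu+\xi$. It is defined window by window. We write $\P^s$ and $\E^s$ for its law and expectation.

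By Proposition \ref{prop:conc}(i) there is $C_0$ such that $\P(\|Z\|\le C_0\mu)\to1$. Suppose that
\begin{equation}\label{bdd}
\|Z\|\le2C_0\mu,\qquad |\xi|_\infty\le\e^{3.4}L^2,
\end{equation}
which has probability tending to one. Then $|\hat\rho|\le2C_0$, so the field and its space derivatives are bounded. The kinetic energy therefore stays $O(\mu)$, so $|\pa_t\hat\rho(t,k)|\le C|k|$, and the time derivative of the field is bounded too. The same reasoning applies when the gas is driven by any convex combination of $F$ and $E[O]$. We fix the $\Lambda_j$ so that all these fields are admissible.

Let $\OO$ be the set of $O\in[-3C_0,3C_0]^H$ for which $E[O]$ is admissible. Then \eqref{bdd} implies $O\in\OO$. For fixed initial data the map $\xi\mapsto O$ is triangular, and it is a translation in each block. Hence, for $\psi\ge0$,
\begin{equation}\label{mix}
\E^s\big[\psi\,\one_{\{O\in\OO\}}\big]=\int_\OO dO\ \E^{E[O]}\big[\psi\ g(O-o(Z)/\mu)\big].
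\end{equation}
Note also that
\begin{equation}\label{vol}
|\OO|\,\sup g\le\exp(\e^{-0.96}).
\end{equation}

\subsection{Step 1: Masking}

Formulas \eqref{mix} and \eqref{vol} control events of exponentially small probability. For events that involve a few particles we need the following inequality.

\begin{prop}\label{prop:mask}
Let $E=E[O]$ with $O\in\OO$, and let $\g$ be a system that moves in $E$ with $\|\g\|\le6L^2$. Let $G:\R^H\to(0,1]$ satisfy
\begin{equation}\label{lip}
|\log G(o)-\log G(o')|\le\e^{-1.4}|o-o'|_1 .
\end{equation}
Then
$$\E^EG\big(o(Z)+o(\g)\big)\le C\,\E^EG\big(o(Z)\big)+e^{-1/\e}.$$
\end{prop}

\begin{cor}\label{cor:sampled}
For $j\le3$ and $\psi\ge0$,
$$\E^s\Big[\one_{\{O\in\OO\}}\sum\psi\big(z_{i_1}(\tau),\dots,z_{i_j}(\tau)\big)\,e^{\kappa\|\g\|}\one_{\{\|\g\|\le6L^2\}}\Big]\le C\mu^j\int\psi\,e^{-\kappa\sum|v_i|^2}.$$
The sum runs over distinct particles $i_1,\dots,i_j$, and $\g$ is the union of their clusters.
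\end{cor}

\begin{proof}
Apply \eqref{mix} and the Mecke formula, and drop the compatibility condition. For fixed $O$ and $\g$, apply Proposition \ref{prop:mask} to $G(o)=g(O-o/\mu)/\sup g$. Then integrate over $\g$ by Lemma \ref{lem:tree}. The remaining integral over $O$ is bounded, by \eqref{mix} with $\psi=1$ and by \eqref{vol}.
\end{proof}

The rest of this step proves Proposition \ref{prop:mask}.

\subsubsection{Cells}

Divide $\T^3$ into cubes of side comparable to $r$. A {\em cell} is a family of clusters of one of two types.

\smallskip\noindent
-- {\em Single particles.} The initial position lies in a given cube, and the initial velocity lies in $[0,r]^3$.

\smallskip\noindent
-- {\em Pairs.} The two particles collide at a time $s$ in a given window contained in $[0,\tau]$. At that time their positions, incoming velocities and outgoing velocities are
$$x\pm\tfrac\e2\om,\qquad V\pm\varrho n,\qquad V\pm\varrho n',\qquad\text{where}\quad\om=\frac{n'-n}{|n'-n|}.$$
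Here $x$ lies in a given cube, $V\in[0,r]^3$ and $\varrho\in[r,2r]$. The unit vectors $n,n'$ lie in coordinate squares of side $r$ around two fixed orthogonal vectors. For small $T$ the squared distance of such a pair is convex on each side of $s$, so there is no other collision.

\smallskip
There are at most $Ch^{-1}r^{-3}$ cells. Rescale the parameters of a cell affinely to $y\in[0,1]^d$, where $d=6$ or $12$. Since $f_0>0$, the density of $\nu$ in the variable $y$ is constant up to a bounded factor. The mass $m$ of a cell satisfies
\begin{equation}\label{mass}
c\mu hr^{14}\le m\le C\mu r^6 .
\end{equation}

The vector $o$ is a smooth function of $y$. For pairs it extends smoothly down to $\varrho=0$, by joining the four lines at time $s$ as prescribed above. Its derivatives of order $l$ in $y$ have $\ell^1$ norm at most $C_lH\e^{al}$. For the variables other than $s$, this holds because $r|k|\le\e^a$. For $s$, it holds because on the window $E$ is a polynomial in $t/h$ with bounded coefficients.

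Let $Y(y)$ be the vector of nonconstant monomials up to a large fixed degree. By Taylor's formula each cell has a linear map $P$ such that
\begin{equation}\label{taylor}
o=\mathrm{const}+PY(y)+O(\e^{20})\quad\text{in }\ell^1.
\end{equation}
This holds together with twenty derivatives in $y$, and down to $\varrho=0$.

\subsubsection{Representation of the source}

\begin{lem}\label{lem:rep}
There are vectors $\mathbf c_\alpha$, indexed by the cells, such that
$$\sum_\alpha|\mathbf c_\alpha|\le\zeta^{-1},\qquad \Big|o(\g)-\sum_\alpha P_\alpha\mathbf c_\alpha\Big|_1\le\e^{3/2}.$$
\end{lem}

\begin{proof}
Let $\ell\in\R^H$ with $|\ell|_\infty=1$, and put $M=\max_\alpha|P_\alpha^{\mathsf T}\ell|$. By separation of convex sets it suffices to prove
\begin{equation}\label{dual}
|\ell\cdot o(\g)|\le\zeta^{-1}M+\e^{3/2}.
\end{equation}
We have
$$\ell\cdot o(\g)=\langle\phi_0,\rho_\g(0)\rangle+\int_0^\tau\langle\phi(t),\rho_\g(t)\rangle\,dt .$$
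Here $\phi_0$ and $\phi(t)$ are trigonometric polynomials of mean zero, and $\phi$ vanishes after the last complete window. Let $U(s,x,v)$ be the integral of $\phi$ over $[s,\tau]$ along the trajectory that passes through $(x,v)$ at time $s$. Thus
\begin{equation}\label{transp}
(\pa_s+v\cdot\nabla_x+E\cdot\nabla_v)U=-\phi,\qquad U(\tau)=0 .
\end{equation}
Put $U_l(s,x)=\nabla_v^lU(s,x,0)$, and write $U_2=A+\theta\,\mathrm{Id}$ with $A$ traceless.

\smallskip\noindent
{\em (a) Quantities controlled by the cells.} By \eqref{taylor}, the derivatives of $\ell\cdot o$ of orders $1$ to $20$, in the parameters other than $s$, are $O(M')$, where $M'=r^{-20}M+\e^3$. For single particles $\ell\cdot o=\phi_0+U(0)$. Hence
\begin{equation}\label{obs0}
\nabla(\phi_0+U_0(0)),\quad U_1(0),\quad U_2(0)\quad\text{are }O(M')\text{ in }C^5_x .
\end{equation}
For pairs, let $\tilde U(s,x,v)$ be the contribution to $\ell\cdot o$ of a trajectory before time $s$. Then
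$$\ell\cdot o=\sum_\pm\Big[\tilde U\big(s,x\pm\tfrac\e2\om,V\pm\varrho n\big)+U\big(s,x\pm\tfrac\e2\om,V\pm\varrho n'\big)\Big].$$
At $\varrho=0$ this gives
$$\Big(1-\frac{\e^2}8(\om\cdot\nabla_x)^2\Big)\pa_\varrho^2(\ell\cdot o)=2\nabla_v^2\tilde U(n,n)+2\nabla_v^2U(n',n')+O(\e^3),$$
and the identity may be differentiated ten times.

The first two derivatives in $n'\in S^2$ determine the traceless part of $\nabla_v^2U$. The $V$--derivatives of this traceless part determine $\nabla_v^3U$ and $\nabla_v^4U$, because a symmetric tensor of the form $\delta_{ij}p_l$ is zero. Therefore
\begin{equation}\label{obs1}
A,\quad U_3,\quad U_4\quad\text{are }O(M')\text{ in }L^\infty_sC^5_x .
\end{equation}

\smallskip\noindent
{\em (b) Smoothing.} Remove the mean of $\rho_\g$ and extend it affinely in $t$ outside $[0,\tau]$. Convolve it in time with a kernel of width $\e$ whose first and second moments vanish, and call the result $\tilde\rho$. By Lemma \ref{lem:reg}, this changes $o(\g)$ by $\lesssim\e^{2-6a}+H\e^{3-3a}$ in $\ell^1$, which is less than $\e^{1.9}$. The same lemma shows that the norm of $\tilde\rho$ in $W^{3,1}_tH^{-5}_x$ is $\lesssim1$.

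We now choose $\mathsf j$, a symmetric traceless tensor $\mathsf S$, a vector field $\mathsf q$ and a function $e(t)$ such that
$$\pa_t\tilde\rho+\dv\mathsf j=0,\qquad \pa_t\mathsf j+\dv\mathsf S=E\tilde\rho,\qquad E\cdot\mathsf j=e(t)+\dv\mathsf q .$$
The mean of $\mathsf j$ is chosen so that $E\tilde\rho-\pa_t\mathsf j$ has mean zero. To find $\mathsf S$ we use the inverse divergence of \cite{DS13}. For a unit vector $\hat k$, the matrix $p\otimes\hat k+\hat k\otimes p-\frac12(p\cdot\hat k)(\mathrm{Id}+\hat k\otimes\hat k)$ is symmetric and traceless, and it maps $\hat k$ to $p$. By \eqref{adm}, the norms of $\mathsf j,\mathsf S,\mathsf q,e$ in $W^{1,1}_tH^{-5}_x$ are $\lesssim1$.

\smallskip\noindent
{\em (c) Integration by parts.} Differentiating \eqref{transp} at $v=0$ gives
\begin{align*}
&\pa_sU_0+E\cdot U_1=-\phi,&&\pa_sU_1+\nabla U_0+U_2E=0,\\
&\pa_sU_2+\nabla U_1+(\nabla U_1)^{\mathsf T}+U_3E=0,&&\pa_s\tr U_3+5\nabla\theta+2\dv A+(\tr U_4)E=0 .
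\end{align*}
Write $\simeq$ for equality up to terms $\lesssim M'$. We use the first three equations in turn, together with \eqref{obs0} and \eqref{obs1}:
\begin{align*}
\langle\phi_0,\tilde\rho(0)\rangle+\int\langle\phi,\tilde\rho\rangle
&\simeq\int\langle\nabla U_0,\mathsf j\rangle-\langle U_1,E\tilde\rho\rangle\\
&\simeq\int\langle\nabla U_1,\mathsf S\rangle-\langle U_2E,\mathsf j\rangle
\ \simeq\ -\int\langle\theta,e+\dv\mathsf q\rangle .
\end{align*}
The trace of the third equation shows that the spatial mean of $\theta$ is $O(M')$. The fourth equation gives $\int\langle\nabla\theta,\mathsf q\rangle\simeq0$. So the whole expression is $\lesssim M'$. Since $r^{-20}=\e^{-0.004}$, this proves \eqref{dual}.
\end{proof}

\subsubsection{Rearrangement of one cell}

\begin{lem}\label{lem:cell}
For every cell, every $|\mathbf c|\le\zeta^{-1}$ and every $G:\R^H\to(0,1]$ that satisfies \eqref{lip},
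$$\E^EG(o(Z)+P\mathbf c)\le\exp\big(C\zeta|\mathbf c|+\e^{3/2}\big)\,\E^EG(o(Z))+\exp(-\e^{-1.005}).$$
\end{lem}

\begin{proof}
Call {\em members} the clusters of $Z$ that belong to the cell. Let $\nu_Z$ be the restriction of $\nu$ to those elements of the cell that are compatible with $Z$.

\smallskip\noindent
{\em (a) The available volume.} Under $\nu/m$, the position at time $t$ of a particle of the cell has density at most $Cr^{-3}$. It lies within $Cr$ of a reference curve $x_*(t)$. By \eqref{touch}, the fraction of the cell excluded by a particle $i$ of $Z$ is at most
$$C\e^2r^{-3}\Big(\e+\int_0^\tau(1+|v_i|)\one_{\{|x_i-x_*|\le Cr\}}\,dt\Big).$$
By Lemma \ref{lem:tree}, the sum of these fractions over $i$ has mean at most $C(T+\e r^{-3})\le1/4$. By Proposition \ref{prop:conc}(i), the mass of $\nu_Z$ is at least $m/2$, except with probability $2e^{-cr^6\mu}$.

\smallskip\noindent
{\em (b) The statistics of the members.} Let $\psi$ be $1$ or a component of $Y$, and put
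$$X=\sum_{\text{members}}\psi-\int\psi\,d\nu_Z .$$
By (a) and \eqref{mass}, adding a member changes $X$ by at most $1+Cm\e^2r^{-3}\le2$. For $|\theta|\le1$, formula \eqref{mecke} gives
$$\big|\E^EXe^{\theta X}\big|=\Big|\E^E\int\psi(\g')\big(e^{\theta X(Z\cup\g')}-e^{\theta X(Z)}\big)\,\nu_Z(d\g')\Big|\le C|\theta|m\,\E^Ee^{\theta X}.$$
Thus $\E^Ee^{\theta X}\le e^{C\theta^2m}$. It follows that $|X|\le\zeta m$, except with probability $2e^{-c\zeta^2m}$.

Since $\zeta^2m\ge c\e^{-1.007}$, the exceptional events in (a) and (b) account for the last term in the lemma. We discard them.

\smallskip\noindent
{\em (c) Resampling.} Choose $q=\lceil\zeta^{-3}\rceil$ members uniformly at random. Let $S$ be the sum of their vectors $Y$, and let $Z^\circ$ be the rest of the configuration. Let $\bar\nu$ be the normalization of $\nu_{Z^\circ}$, and let $\bar Y=\int Y\,d\bar\nu$. By (a), $\bar\nu$ has bounded density. By (b) and Hoeffding's inequality for sampling,
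\begin{equation}\label{typ}
|S-q\bar Y|\le Cq\zeta
\end{equation}
holds with conditional probability at least $1-\e^{10}$, given $Z$.

Now condition on $Z^\circ$. The chosen members then have the law $\bar\nu^{\otimes q}$, conditioned on mutual compatibility. By \eqref{taylor} and \eqref{lip} there is a function $\tilde G$ such that
$$G(o(Z)+P\mathbf c')=(1+O(\e^5))\,\tilde G(S+\mathbf c')\qquad\text{for all }\mathbf c',$$
and $\log\tilde G$ has Lipschitz constant at most $\e^{-3}$. It therefore remains to prove
\begin{equation}\label{goal}
\int\one_{\eqref{typ}}\,\tilde G(S+\mathbf c)\,d\bar\nu^{\otimes q}\le e^{C\zeta|\mathbf c|+\e^{1.7}}\int\one_{\{\text{compatible}\}}\,\tilde G(S)\,d\bar\nu^{\otimes q}.
\end{equation}

Add to $S$ an independent centred Gaussian vector of covariance $\e^{20}\mathrm{Id}$. Each side changes by a factor $1+O(\e^5)$. On the left we may also require the Gaussian vector to have norm at most $1$. Let $p_q$ be the density of the new sum, and let $\mathcal B$ be the ball in \eqref{typ} with three times the radius.

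By Lemma \ref{lem:llt}, $\log p_q$ and $\log p_{q-2}$ have gradients $O(\zeta)$ on a neighbourhood of $\mathcal B$. Hence the left side of \eqref{goal} is at most $e^{C\zeta|\mathbf c|}\int_{\mathcal B}\tilde Gp_q$.

Two given members are incompatible with probability at most $C\e^2r^{-3}$. On $\mathcal B$, bounded translates of $p_{q-2}$ are comparable to $p_q$. Incompatible tuples therefore contribute at most $Cq^2\e^2r^{-3}p_q\le\e^{1.8}p_q$ to the density on $\mathcal B$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mask}]
By Lemma \ref{lem:rep} and \eqref{lip}, we may replace $o(\g)$ by $\sum_\alpha P_\alpha\mathbf c_\alpha$ at the cost of a bounded factor. Apply Lemma \ref{lem:cell} to one cell after another, each time with a translate of $G$. The exponents add up to at most $C\zeta\sum|\mathbf c_\alpha|+C\e^{3/2}h^{-1}r^{-3}\le C$. The additive errors sum to less than $e^{-1/\e}$.
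\end{proof}

\subsection{Step 2: Shadowing}\label{sec:shadow}

We return to the true system. For a collision $c$ at time $t_c$, let $d_c$ be the minimum of $\e$, of $t_c$, and of the gaps at time $t_c$ between either colliding particle and any third particle. Put
\begin{equation}\label{W}
W_c=u_c^{-2}+|w_c|^{-4}+(d_c^{-1}-\e^{-1}).
\end{equation}
The {\em normal speed} of a pair is the absolute value of the time derivative of its gap.

\begin{defi}\label{def:reg}
A trajectory is {\em regular up to time $\tau$} if the following conditions hold on $[0,\tau]$.
\begin{itemize}
\item[(R0)] At time zero, $\|Z\|\le C_0\mu$, each particle has weight at most $L^2$, and all gaps exceed $2\e^{2+b}$. Also $|\pa_t\hat\rho(0,k)-\hat\rho_1(k)|\le h$ for $|k|\le\e^{-a}$.
\item[(R1)] Every cluster has weight at most $L^2$.
\item[(R2)] No particle has gaps $\le\e^{2+b}$ with two other particles at the same time.
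\item[(R3)] No pair has gap $\le\e^{3+2b}$ and normal speed $\le\e^{1+b}$ at the same time.
\item[(R4)] $\sum_cW_c\le\e^{-2-b}$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop:shadow}
Fix $\tau>0$, and fix $\xi$ as in \eqref{bdd}. There is an injective map $Z\mapsto Z'$, defined for almost all initial data that are regular up to time $\tau$, with the following properties.

(i) The sampled trajectory with data $Z'$ and noise $\xi$ has $O\in\OO$. It has the same clusters as the true trajectory, and their weights change by a factor at most $2$. At time $\tau$ the positions agree, and the velocities differ by at most $\e^2$.

(ii) For each measurable subset $\mathcal A$ of the domain, with image $\mathcal A'$, we have $\P(\mathcal A)\le C\,\P(\mathcal A')$.
\end{prop}

The proof occupies the rest of this step. For $\la\in[0,1]$, consider the gas driven by
$$E_\la=(1-\la)F+\la E[O],$$
where $F$ and $O=o(Z)/\mu+\xi$ are computed from its own trajectory. Starting from $\la=0$, we vary the initial velocities with $\la$ so that {\em the positions at times $0$ and $\tau$ stay fixed}. We write $\delta$ for the derivative in $\la$.

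We first estimate this derivative, assuming (R0)--(R4) with all thresholds relaxed by a factor $2$. Under this assumption,
\begin{equation}\label{lower}
u_c\ge c\e^{1+b/2},\qquad |w_c|\ge\e^{0.51},\qquad d_c\ge c\e^{2+b}.
\end{equation}
Moreover, before a collision $c$ both particles fly without collisions for a time $\gtrsim d_c$. A collision with a third particle is excluded by the definition of $d_c$. An earlier collision of the same pair is excluded because $|w_c|\gg\e$ makes the squared distance of the pair convex during this time.

\subsubsection{The sampling error}

Put $\Delta=E[O]-F$. Extend $\rho$ to negative times as $\rho(0)+t\rho_1$. Let $\sD$ be the time primitive of $\Delta$ obtained by omitting $d/dt$ in \eqref{EO} and subtracting $\int_0^tF$.

By Lemma \ref{lem:reg} and (R0), $\pa_t^2\hat\rho$ is the sum of a function of variation $\lesssim|k|^3$ and a measure of total variation $\lesssim h|k|^3$, for $|k|\le\e^{-a}$. The spline reproduces cubics. Hence the error in the primitive at time $t$ is at most $Ch^3$ times the variation of that function on $[t-Ch,t]$, plus $Ch^2$ times the variation of that measure on the same interval.

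The noise contributes $\lesssim\e^{3.4}$ to $\sD$ and $\lesssim\e^{3.4}/h$ to $\Delta$. The modes $|k|>\e^{-a}$ are negligible because $\Phi$ is smooth. Since $h^{7/2}\le\sigma$, we obtain, with values in $C^2_x$,
\begin{equation}\label{err}
\|\sD\|_{L^\infty_t}\lesssim h^3,\qquad \|\sD\|_{L^2_t}\lesssim\sigma,\qquad \|\Delta\|_{L^\infty_t}\lesssim h^2,\qquad \|\Delta\|_{L^1_t}\lesssim\e^{2.4}.
\end{equation}

\subsubsection{The linearized boundary value problem}

Let $J_i(t)=\delta x_i(t)$, so that $J(0)=J(\tau)=0$. Between collisions,
\begin{equation}\label{jac}
\ddot J_i=\nabla E_\la(t,x_i)J_i+(\Delta+\Gamma)(t,x_i).
\end{equation}
Here $\Gamma$ is the change of the field caused by $J$. It is linear in $J$, and
\begin{equation}\label{Gamma}
\|\Gamma\|_{L^\infty_tC^2_x}\le\frac C\mu\,\sup_t\sum_i|J_i(t)| .
\end{equation}

At a collision of $i$ and $j$, let $J_*$ be the incoming value of $J_i-J_j$. Differentiating the contact condition gives
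\begin{equation}\label{contact}
\delta t_c=\frac{\om\cdot J_*}u,\qquad \e\,\delta\om=\Pi J_*=J_*+w\,\delta t_c,\qquad\text{where}\quad\Pi=\mathrm{Id}+\frac{w\otimes\om}u .
\end{equation}
Differentiating the collision rule then gives
$$J^+=RJ^-,\qquad \dot J^+=R\big(\dot J^-+(K+K')J^-\big).$$
In these formulas $R$ is the orthogonal reflection that acts on the velocities. The symmetric matrices $K$ and $K'$ have the quadratic forms
\begin{equation}\label{K}
K(J)=\frac u\e\,|\Pi J_*|^2,\qquad K'(J)=\frac{(E_\la(t_c,x_i)-E_\la(t_c,x_j))\cdot\om}u\,(\om\cdot J_*)^2 .
\end{equation}
The positivity of $K$ expresses the convexity of the spheres.

For a cluster $\g$ define
$$\QQ_\g(J)=\sum_{i\in\g}\int\big(|\dot J_i|^2+J_i\cdot\nabla E_\la J_i\big)\,dt+\sum_{c\in\g}(K_c+K_c')(J).$$
By \eqref{contact},
$$|K'(J)|\le C\e u\,|\delta t_c|^2\le C\frac{\e^2}{|w|^2}K(J)+C\frac{\e u}{|w|^2}|J|^2 .$$
We separate the collisions with $|w|>\e^{0.4}$ from the others. Lemma \ref{lem:reg} and (R4) give
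$$\sum_{c\in\g}\frac{\e u_c}{|w_c|^2}\le\e^{0.2}\sum_{c\in\g}u_c+\e^{2.2}\sum_c|w_c|^{-4}\lesssim\e^{0.19}.$$

Consider any $J$ that satisfies $J^+=RJ^-$ at collisions and vanishes at one end of the time interval. For such $J$ we have $\sup|J|^2\le T\int|\dot J|^2$. Hence, for small $T$,
\begin{equation}\label{coer}
\QQ_\g(J)\ge c\Big(\int|\dot J|^2dt+\sum_{c\in\g}K_c(J)+\sum_{c\in\g}\frac\e{u_c}(\om_c\cdot J_*)^2\Big).
\end{equation}
The same inequality holds on subintervals of $[0,\tau]$.

Multiplying \eqref{jac} by $J_i$ and integrating, we find
$$\QQ_\g(J)=-\sum_{i\in\g}\int(\Delta+\Gamma)(t,x_i)\cdot J_i\,dt .$$
Write $\Delta(t,x_i)=\frac d{dt}\sD(t,x_i)-v_i\cdot\nabla\sD$ and integrate by parts. By \eqref{err}, the resulting integrals are $\lesssim\sigma\QQ_\g^{1/2}$. At a collision, $J_i$ and $J_j$ have opposite jumps, and the two particles are at distance $\e$. The boundary terms are therefore bounded by
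$$CL^Ch^3\sum_{c\in\g}\e\,|\om_c\cdot J_*|\lesssim h^3\Big(\e\sum_{c\in\g}u_c\Big)^{1/2}\QQ_\g^{1/2}\lesssim\sigma\QQ_\g^{1/2}.$$
If $\g$ has $n_\g$ particles, it follows that
$$\sup_t|J_\g|\le C\QQ_\g^{1/2}\le CL^C\sigma+CT\sqrt{n_\g}\,\|\Gamma\|_\infty .$$
We sum over the clusters in \eqref{Gamma}. For small $T$ the last term is absorbed. Therefore $\|\Gamma\|_{L^\infty_tC^2_x}\lesssim\sigma$, and $\QQ_\g\lesssim\sigma^2$ for every cluster.

With $\Delta=0$ the same computation gives $J=0$. So the derivative of the final positions with respect to the initial velocities is invertible.

On a flight between collisions, $\dot J_i-\sD(t,x_i)$ varies by $\lesssim\sigma$. On a flight that ends at $c$ this gives $|\dot J_i|\lesssim\sigma d_c^{-1/2}+h^3\lesssim\sigma d_c^{-1/2}$. Collecting the estimates,
\begin{equation}\label{var}
|J_i|\lesssim\sigma,\qquad |\delta t_c|\lesssim\frac\sigma{u_c},\qquad |\delta\om_c|\lesssim\frac\sigma{\sqrt{\e u_c}},\qquad |\delta w_c|\lesssim\frac\sigma{\sqrt{d_c}} .
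\end{equation}
At a collision we also have $|KJ|\le\|K\|^{1/2}K(J)^{1/2}\lesssim\sigma(\e u)^{-1/2}$. For a particle without collisions, $\dot J_i$ has mean zero, so $|\dot J_i|\lesssim h^3$. Consequently, at all times,
\begin{equation}\label{vel}
|\dot J_i|\le\e^{2.2}.
\end{equation}
At time zero, (R4) gives
\begin{equation}\label{vel0}
\sum_i|\dot J_i(0)|\lesssim\mu h^3+\sigma\sum_cd_c^{-1/2}\lesssim\e^{1/2}.
\end{equation}

\subsubsection{Continuation}

As long as the collisions are transversal and binary, the final positions are $C^1$ functions of $\la$ and of the initial data. The implicit function theorem therefore gives a unique local continuation in $\la$. We check that the relaxed conditions never fail.

Conditions (R0) and (R1) persist by \eqref{vel}. Condition (R2) persists because $|J_i|\lesssim\sigma$. For (R3), fix a time and a pair with small gap. By (R2), neither particle collides with a third one at that time, for any $\la$. The normal speed is unchanged by a collision of the pair itself. Hence the gap varies by $\lesssim\sigma$ and the normal speed by $\lesssim\e^{2.2}$, both far below the thresholds. Finally, \eqref{lower} and \eqref{var} give $|\delta W_c|\le\e^{0.1}W_c$, so (R4) persists.

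At a limiting value of $\la$ the trajectories converge. A new contact in the interior of $[0,\tau]$ would be grazing or triple, which (R2) and (R3) exclude. No contact can reach the times $0$ or $\tau$, where the positions are fixed with positive gaps.

The continuation therefore reaches $\la=1$ with the same collisions, and it defines $Z'$. Uniqueness of the continuation, run backwards, gives injectivity. This proves (i).

\subsubsection{Comparison of the measures}

Let $\mathcal D_\la$ be the absolute value of the determinant of the derivative of the final positions with respect to the initial velocities. The map $Z\mapsto Z'$ has Jacobian $\mathcal D_0/\mathcal D_1$. By \eqref{vel0} and Hypothesis \ref{hyp}, the product $\prod f_0(z_i)$ changes by a bounded factor. So it suffices to compare $\mathcal D_0$ with $\mathcal D_1$.

Let $D_\g$ be the corresponding determinant for the cluster $\g$ alone, with $E_\la$ regarded as a prescribed field. In Appendix B we prove that
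\begin{equation}\label{det1}
\Big|\log\mathcal D_\la-\sum_\g\log D_\g\Big|\le C
\end{equation}
and
\begin{equation}\label{det2}
|\delta\log D_\g|\lesssim\e^{2.4}+\sigma\e^{-1-b}\sum_{c\in\g}W_c .
\end{equation}
There are $O(\mu)$ clusters. By (R4), the sum of the right side of \eqref{det2} over all of them is $\lesssim\e^{0.4}+\e^{0.3-2b}$. Thus $\mathcal D_1\le C\mathcal D_0$, which proves (ii). \qed

\subsection{Step 3: Exclusion of singularities}\label{sec:boot}

Average Proposition \ref{prop:shadow} over $\xi$ and apply Corollary \ref{cor:sampled}. This gives Lanford's bound for the true system: for $j\le3$ and $\psi\ge0$,
\begin{equation}\label{apriori}
\E\Big[\one_{\{\text{regular up to }\tau\}}\sum\psi\big(z_{i_1}(\tau),\dots,z_{i_j}(\tau)\big)\,e^{\kappa\|\g\|/2}\Big]\le C\mu^j\int\psi^+e^{-\kappa\sum|v_i|^2}.
\end{equation}
Here $\psi^+$ is the supremum of $\psi$ over changes of each velocity by at most $\e^2$. The positions are not changed.

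\begin{prop}\label{prop:boot}
With probability tending to one, the trajectory is regular up to time $T$.
\end{prop}

\begin{proof}
{\em Initial conditions.} At time zero the rescaled correlation functions are at most $f_0^{\otimes j}$, and the first one equals $f_0(1+O(\e))$. So a gap below $2\e^{2+b}$ has probability $O(\e^b)$, and a particle of weight above $L^2$ has negligible probability. The remaining conditions in (R0) follow from Proposition \ref{prop:conc}(i) with $\tau=0$ and $\eta=\e^{0.96}$.

Assume (R0). Let $\tau_*$ be the first time at which one of (R1)--(R4) fails. Up to that time all speeds are at most $CL$.

\smallskip\noindent
{\em Failure of (R2) or (R3).} Put $t_1=c\e^{2+b}L^{-2}$. By (R0), $\tau_*\ge t_1$.

If (R2) fails at $\tau_*$, then throughout $(\tau_*-t_1,\tau_*)$ some particle has two gaps at most $2\e^{2+b}$. By \eqref{apriori}, the expected time spent in this situation before $\min(\tau_*,T)$ is at most
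$$C\mu^3(\e^2\e^{2+b})^2=C\e^{2+2b}.$$

Suppose instead that (R3) fails while (R2) holds. The pair concerned has no collision with a third particle in $(\tau_*-t_1,\tau_*)$, and its normal speed varies at rate at most $CL^2/\e$. Throughout that interval its normal speed is at most $C\e^{1+b}$, and its gap is at most $C\e^{3+2b}$. The expected time spent in this situation is at most
$$C\mu^2\e^2\,\e^{3+2b}\,\e^{1+b}=C\e^{2+3b}.$$
Dividing by $t_1$, we see that both failures have probability $\lesssim\e^b$.

\smallskip\noindent
{\em Failure of (R1) or (R4).} These conditions can fail only at a collision. We may now assume that all collisions with $t_c\le\tau_*$ have $u_c>\e^{1+b}$ and $d_c>\e^3$. In the sums below we keep only such collisions.

For small $\iota>0$, during the time $\iota$ before a collision the gap of the pair is less than $2\iota u$. Apply \eqref{apriori} with the factor $\iota^{-1}\one_{\{0<\text{gap}<2\iota u\}}$, integrate over $\tau$, and let $\iota\to0$ by Fatou's lemma. The velocity changes in $\psi^+$ are negligible compared with $u$. We obtain
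$$\E\sum_{t_c\le\min(\tau_*,T)}W_c\le C\mu\int_{u>\e^{1+b}/2}u\,\Big(u^{-2}+|w|^{-4}+\int_{\e^3}^\e\frac{ds}s\Big)e^{-c|w|^2}\,dw\,d\om\lesssim\mu .$$
The inner integral accounts both for a nearby third particle, with $j=3$ in \eqref{apriori}, and for the case $d_c=t_c$. By Markov's inequality, (R4) fails at $\tau_*\le T$ with probability $\lesssim\e^b$.

If (R1) fails, then the two clusters that merge at $\tau_*$ have total weight above $L^2$. We repeat the computation, now using the factor $e^{\kappa\|\g\|/2}$ in \eqref{apriori}. The probability is at most $C\mu e^{-\kappa L^2/2}$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm}}

The statement about the collision graph is (R1). We first prove \eqref{lln} for the sampled system with horizon $\tau=t>0$.

By \eqref{mix}, \eqref{vol} and Proposition \ref{prop:conc}, for each $s\le t$ and each bounded continuous $\varphi$,
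\begin{equation}\label{close}
\pi_s(\varphi)-\int\varphi f^{E[O]}(s)\longrightarrow0\qquad\text{in $\P^s$--probability}.
\end{equation}
The fields $F$ and $F[f^{E[O]}]$ are uniformly Lipschitz in $(s,x)$ under \eqref{bdd}. So \eqref{close} implies that their difference tends to zero uniformly, in probability. Under \eqref{bdd} we also have $\|E[O]-F\|_\infty\le Ch$. Hence
$$\big\|E[O]-F[f^{E[O]}]\big\|_\infty\longrightarrow0\qquad\text{in probability}.$$

By Appendix C, the map $E\mapsto F[f^E]$ is a contraction, with fixed point $F[f]$. Therefore $E[O]\to F[f]$ and $f^{E[O]}\to f$. Then \eqref{close} gives \eqref{lln} in $\P^s$--probability.

By Propositions \ref{prop:shadow} and \ref{prop:boot}, for every $\eta>0$,
$$\P\Big(\Big|\pi_t(\varphi)-\int\varphi f(t)\Big|>2\eta\Big)\le C\,\P^s\Big(\Big|\pi_t(\varphi)-\int\varphi f(t)\Big|>\eta\Big)+o(1)\longrightarrow0 .$$
The case $t=0$ is contained in Proposition \ref{prop:conc}. Finally, the number of particles divided by $\mu$ has bounded moments of all orders, so the convergence holds in every $L^p$. \qed

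\subsection{Concluding remarks}

The smallness of $T$ is used in an essential way twice. It keeps the collision graph subcritical, so that a cluster can be removed without changing any other trajectory in a prescribed field. It also excludes conjugate points in \eqref{coer}. An extension to long times would need a masking inequality that tolerates a giant cluster.

The smoothness of $\Phi$ keeps the number of observed spatial modes small. For a singular tail, the modes that act on the collisions become too numerous for Lemma \ref{lem:cell}.

\appendix
\section{A local limit estimate}

\begin{lem}\label{lem:llt}
Let $y_1,y_2,\dots$ be independent and identically distributed in $[0,1]^d$, with density at most $C_1$. Put $\bar Y=\E Y(y_1)$. Let $p_n$ be the density of $\sum_{i\le n}Y(y_i)$ plus an independent centred Gaussian vector of covariance $\e^{20}\mathrm{Id}$. If $n\in\{q-2,q\}$ and $|s-q\bar Y|\le C_1q\zeta$, then $|\nabla\log p_n(s)|\le C\zeta$, with $C$ depending on $C_1$.
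\end{lem}

\begin{proof}
The polynomials $e\cdot Y$ with $|e|=1$ form a compact family of nonconstant polynomials. For each of them some partial derivative is bounded away from zero, outside a set of measure $1/(4C_1)$. On each coordinate line, the region where this holds is a bounded number of intervals.

It follows that, for any frequency $\eta$, the phase $\eta\cdot Y$ is at distance at least $c\min(1,|\eta|)$ from any prescribed value modulo $2\pi$, with probability at least $1/2$. Hence
$$|\E e^{i\eta\cdot Y}|\le\exp\big(-c\min(1,|\eta|^2)\big).$$
In particular, the covariance of $Y$ is bounded below.

There is therefore a vector $\theta=O(\zeta)$ such that the normalized density $p^\theta(s')\propto e^{\theta\cdot s'}p_n(s')$ has mean $s$. The tilted variables satisfy the same hypotheses, with $2C_1$ in place of $C_1$.

We apply Fourier inversion to $p^\theta$. The frequencies $|\eta|\ge1$ contribute at most $\e^{-C}e^{-cq}$. For $|\eta|\le1$ we use the bound above, together with the Gaussian approximation on the scale $q^{-1/2}$. If $d'$ is the dimension of $Y$, this gives
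$$p^\theta(s)\ge cq^{-d'/2},\qquad |\nabla p^\theta(s)|\le Cq^{-(d'+1)/2}.$$
Hence $|\nabla\log p_n(s)|\le|\theta|+Cq^{-1/2}\le C\zeta$.
\end{proof}

\section{The determinants}

We use the notation of Section \ref{sec:shadow}.

\medskip\noindent
{\bf Proof of \eqref{det1}.} In \eqref{jac}, set $\Delta=0$ and replace $\Gamma$ by $\theta\Gamma$, with $\theta\in[0,1]$. Let $\sX$ be the matrix solution with $\sX(0)=0$ and $\dot\sX(0)=\mathrm{Id}$. Then $|\det\sX(\tau)|$ equals $\prod_\g D_\g$ for $\theta=0$, and it equals $\mathcal D_\la$ for $\theta=1$.

The vector $(\Gamma(t,x_i))_i$ has the form $\int_{[0,t]}N(t,dt')J(t')$. Each Fourier mode contributes to $N$ matrices of rank one, of total norm at most $C|k|^2|\hat\Phi(k)|$. So $N(t,\cdot)$ has bounded total variation in trace norm.

Let $\mathsf H(t)$ be the position at time $\tau$ produced by a unit impulse at time $t$, starting from rest. Then
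$$\pa_\theta\log|\det\sX(\tau)|=\int_0^\tau dt\int_{[0,t]}\tr\big(N(t,dt')\,\sX(t')\sX(\tau)^{-1}\mathsf H(t)\big).$$
For $t'\le t$, the matrix $-\sX(t')\sX(\tau)^{-1}\mathsf H(t)$ is the response at time $t'$ to that impulse, under the boundary conditions $J(0)=J(\tau)=0$. Its operator norm is bounded, by \eqref{coer} and \eqref{Gamma}. This proves \eqref{det1}. \qed

\medskip\noindent
{\bf Proof of \eqref{det2}.} Now let $\sX$ be the solution just described for the single cluster $\g$, with $\theta=0$. Let $\tilde\sX$ be the solution with $\tilde\sX(\tau)=0$ and derivative $-\mathrm{Id}$ at time $\tau$. By \eqref{coer}, both matrices are invertible for $0<t<\tau$. The matrices
$$\sB=\dot\sX\sX^{-1},\qquad \tilde\sB=-\dot{\tilde\sX}\tilde\sX^{-1}$$
are symmetric. Their quadratic forms are the minima of $\QQ_\g$ on $[0,t]$ and on $[t,\tau]$, when $J(t)$ is prescribed and $J$ vanishes at the other end. Conservation of the Wronskian gives
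$$D_\g=|\det\sX|\,|\det\tilde\sX|\,\det(\sB+\tilde\sB).$$
We vary the ingredients of the linearized flow one at a time.

\smallskip\noindent
{\em The field between collisions.} Its contribution is $\int\tr\big((\sB+\tilde\sB)^{-1}\delta(\nabla E_\la)\big)dt$. The inverse matrix is bounded by \eqref{coer}. By \eqref{err} and \eqref{var}, this contribution is $\lesssim\e^{2.4}$.

\smallskip
At a collision, take $\sX$ and $\sB$ just before it, and $\tilde\sX$ and $\tilde\sB$ just after it. Put $\hat K=K+K'$ and $\sC=R\tilde\sB R$. The last determinant in the formula for $D_\g$ becomes $\det\sG^{-1}$, where
$$\sG^{-1}=\sB+\hat K+\sC\ge c\,(\mathrm{Id}+\sB+K)$$
by \eqref{coer}.

Let $\mathsf P$ be the projection on the six coordinates of the colliding pair. Testing with a function $J$ supported on the last flight of the pair gives $\|\mathsf P\sB\mathsf P\|\lesssim1/d_c$. Also $\|K\|\lesssim(\e u)^{-1}$ and $\|K'\|\le C\e/u$. Therefore
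\begin{equation}\label{B1}
\|\mathsf P\sB\sG^{1/2}\|\lesssim d_c^{-1/2},\qquad \|\hat K\sG^{1/2}\|\lesssim(\e u)^{-1/2},\qquad \|K^{1/2}\sG^{1/2}\|\le C .
\end{equation}

\smallskip\noindent
{\em The reflection.} The matrix $\mathsf A=R\,\delta R$ is antisymmetric, acts only on the pair, and has norm $O(|\delta\om|)$. Its contribution is
$$\tr\big(\sG[\sC,\mathsf A]\big)=-\tr\big(\sG[\sB+\hat K,\mathsf A]\big).$$
By \eqref{B1}, this is $\lesssim|\delta\om|\,\big(d_c^{-1/2}+(\e u)^{-1/2}\big)$ in absolute value.

\smallskip\noindent
{\em The collision time.} We use $\dot\sB=-\sB^2+\nabla E_\la$ and $\dot{\tilde\sB}=\tilde\sB^2-\nabla E_\la$. Up to a bounded term, the derivative of $\log D_\g$ with respect to $t_c$ is
$$\tr\big(\sB-\sC+\sG(\sC^2-\sB^2)\big)=\tr\big(\hat K\sG(\sB-\sC)\big)=\tr\big(2\hat K\sG\sB+\hat K\sG\hat K-\hat K\big).$$
The contribution is therefore $\lesssim|\delta t_c|\,\big(d_c^{-1}+(\e u)^{-1}\big)$.

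\smallskip\noindent
{\em The matrix $\hat K$.} Its contribution is $\tr(\sG\,\delta\hat K)$. From \eqref{contact},
$$\delta\Pi=\frac{w\otimes\delta\om}u\,\Pi+\frac{(\Pi\,\delta w)\otimes\om}u,\qquad |\delta u|\lesssim|\delta\om|+|\delta w| .$$
With the last bound in \eqref{B1}, this gives
$$|\tr(\sG\,\delta K)|\lesssim\frac{|\delta\om|}u+\frac{|\delta w|}{\e^{1/2}u^{3/2}} .$$
From \eqref{K}, \eqref{adm} and \eqref{err},
$$\|\delta K'\|\lesssim\frac\e u\Big(h^2+|\delta t_c|+\frac{|\delta\om|+|\delta w|}u\Big).$$

\smallskip
It remains to insert \eqref{var} and to use
$$u^{-1}\le W_c^{1/2},\qquad d_c^{-1}\le\e^{-1}+W_c,\qquad 1\lesssim W_c\le2\e^{-2-b}.$$
Each contribution of the collision $c$ is then $\lesssim\sigma\e^{-1-b}W_c$. This proves \eqref{det2}. \qed

\section{The kinetic equation}

We recall the standard local theory; see \cite{CIP94}. Let $E$ be continuous in time, with $\|E\|_\infty\le\Lambda_0$ and $\|\nabla E\|_\infty\le\Lambda_1$. Along its characteristics, speeds change by at most $\Lambda_0T$.

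Use the supremum norm with weight $\exp(\beta(t)|v|^2)$, where $\beta(t)$ decreases linearly from $\beta/2$ to $\beta/4$ on $[0,T]$. In this norm, the time integral of $Q$ along characteristics is a bilinear operator whose norm tends to zero with $T$. The contraction principle gives a unique mild solution $f^E$, which is the sum of the Boltzmann series. It is nonnegative and has mass one.

Derivatives in $x$ and $v$ act on $Q$ by the Leibniz rule. By Hypothesis \ref{hyp}, the same argument bounds $\nabla_{x,v}f^E$ in this norm.

The difference $f^E-f^{E'}$ solves a linear equation with source $(E'-E)\cdot\nabla_vf^{E'}$. Hence
$$|f^E-f^{E'}|\le CT\,\|E-E'\|_\infty\,e^{-c|v|^2}.$$
Thus, for small $T$, the map $E\mapsto F[f^E]$ is a contraction in the uniform norm. Its fixed point gives the solution $f$ of \eqref{VB}.

\end{document}
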